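# Generic Hyperbolicity for the Two-Dimensional Stochastic Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stable manifold theorem for stochastic partial differential equations (spde's) applies to stationary solutions with no zero Lyapunov exponent. We show that this hypothesis holds generically, at every viscosity, for the Navier–Stokes equations on a non-square rectangular torus, driven by additive white-in-time noise with a power-law spectrum. Every Lyapunov exponent is a real-analytic function of the deterministic body force. The forces for which some exponent vanishes form a nowhere dense analytic set, which meets each line parallel to the lowest Kolmogorov mode in finitely many points (Theorem 2.1). For all other forces, the stationary solution has smooth, transversal local stable and unstable manifolds (Theorem 4.1). The proof combines a spectral gap for the motion of tangent planes with analytic continuation from a strongly sheared regime.

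*AMS subject classifications.* 60H15, 37H15, 35Q30, 37L55.

*Key words and phrases.* Stochastic Navier–Stokes equations, stationary solution, Lyapunov spectrum, analyticity, hyperbolicity, local stable and unstable manifolds.

## 1. Introduction. Hyperbolicity of the stationary flow

In [M-Z-Z], Mohammed, Zhang and Zhao constructed smooth stable and unstable manifolds near a stationary solution of a semilinear spde. Their theorem requires that no Lyapunov exponent be zero, and this remains an assumption in their applications. For deterministic equilibria and periodic orbits, generic hyperbolicity comes from transversality arguments (see, e.g., [J-R]). A stationary solution of a non-degenerate spde, by contrast, visits the whole state space, and its exponents depend on the global dynamics.

Our objective is to prove that hyperbolicity is nevertheless generic for the untruncated two-dimensional stochastic Navier–Stokes equations. The viscosity and the strength of the noise are arbitrary, and only the time-independent body force is perturbed.

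For noise of the type considered here, the top exponent was shown to be finite in [H-P-R-Y], following [H-R]. Uniqueness of the stationary law of the tangent direction was proved in [L-L-L] and [P-R]; the latter article leaves the spectral gap open. For finite-rank noise, [L-L-L-Z] constructs forces with a positive top exponent and SRB sample measures. These works do not exclude zero exponents or give analytic dependence on the force. The finite-dimensional model for our analyticity result is Peres's theorem on random matrix products [Pe].

We first fix the setting. Let $\kappa\ge1$ and $\mathbb T=(\mathbb R/2\pi\kappa^{-1}\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$. Up to scaling and exchange of the axes, this is the general rectangular torus. Let $H$ be the space of mean-zero, divergence-free $L^2$ vector fields on $\mathbb T$, with norm $|\cdot|$ and Leray projection $\Pi$. Set
$$A=-\Delta,\qquad B(u,v)=\Pi(u\cdot\nabla v),\qquad L_uv=B(u,v)+B(v,u).$$
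Then $A\ge1$. The Sobolev space $H^r$ has norm $|u|_r=|A^{r/2}u|$. We study
$$du=[-\nu Au-B(u,u)+f]\,dt+Q\,dW.\tag{1.1}$$
Here $\nu>0$, $W$ is a cylindrical Brownian motion on $H$, and $Q$ is diagonal in the real Fourier basis. We assume throughout that, for some $\alpha>3$, the eigenvalues of $Q$ at wave vector $p$ lie between two fixed positive multiples of $|p|^{-\alpha}$. The force $f$ ranges over $H^\alpha=QH$.

Put $s=\alpha-1$. Equation (1.1) is pathwise well posed in $H^s$, and its solution depends continuously on the initial value and on the stochastic convolution (cf. [K-S], Chapter 2). It has a unique invariant probability measure $\mu$, which is mixing. This is a classical type of result [F-M], and a proof is included in Lemma 3.7.

Let $\Omega=C(\mathbb R,H^s)$, with the shift $\theta_t$ and the law $\mathbb P$ of the stationary solution. For $u_0\in H$ define $U(t,u_0,\omega)=\omega(t)+w(t)$, where
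$$w'=-\nu Aw-L_{\omega}w-B(w,w),\qquad w(0)=u_0-\omega(0).\tag{1.2}$$
Almost surely, this is the solution of (1.1) from $u_0$ with the noise that drives $\omega$. The pair $(U,\theta)$ is a perfect cocycle. The random variable $Y(\omega)=\omega(0)$ is a stationary point for it: $U(t,Y(\omega),\omega)=Y(\theta_t\omega)$.

Along any path $u$, let $J_{r,t}$ be the solution operator of
$$v'=-\nu Av-L_uv,\tag{1.3}$$
and write $J_t=J_{0,t}$. Along $\omega$ we have $J_t=DU(t,Y(\omega),\omega)$. For an operator $T$, denote by $\mathsf s_k(T)$ its $k$-th singular value and by $T^{(k)}$ its $k$-th exterior power.

We use the multiplicative ergodic theorem in the following form ([Ru], [L-L]). Its hypotheses will follow from Lemmas 3.3 and 3.6.

**Theorem 1.1.** *Let $(J,\theta)$ be a measurable cocycle of compact injective operators over an invertible ergodic base, with $\mathbb E\sup_{0\le r\le t\le1}\log^+\|J_{r,t}\|<\infty$. Then the limits*
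$$\lambda_k=\lim_{t\to\infty}t^{-1}\log\mathsf s_k(J_t)\in[-\infty,\infty)$$
*exist almost surely, are non-random, and tend to $-\infty$. Moreover,*
$$\Lambda_k:=\lambda_1+\dots+\lambda_k=\lim_n n^{-1}\mathbb E\log\|J_n^{(k)}\|.$$
*If $\lambda_j>\lambda_{j+1}$, there is a measurable splitting $H=E(\omega)\oplus F(\omega)$ with $\dim E=j$ and $J_nE(\omega)=E(\theta_n\omega)$. The closed space $F(\omega)$ consists of the vectors with growth rate at most $\lambda_{j+1}$, and $n^{-1}\log\|J_n|_{F}\|\to\lambda_{j+1}$.*

**Definition 1.1.** The stationary solution of (1.1) is *hyperbolic* if $\lambda_k(f)\ne0$ for all $k\ge1$. We denote by $\mathcal N\subset H^\alpha$ the set of forces for which it is not hyperbolic.

## 2. The generic hyperbolicity theorem

A function on $H^\alpha$ is called real-analytic if it extends holomorphically to a complex neighborhood of each point. Let $f_*=(\sin x_2,0)$ be the lowest Kolmogorov mode.

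**Theorem 2.1** (Generic hyperbolicity). *Fix any $\nu>0$ and any $Q$ as above.*

*(a) For every $f\in H^\alpha$, the exponents are finite and $\lambda_1(f)>\lambda_2(f)>\cdots$.*

*(b) Each $\lambda_k:H^\alpha\to\mathbb R$ is real-analytic.*

*Assume further that the torus is not square, so that $\kappa>1$.*

*(c) For every $f\in H^\alpha$, $\lambda_1(f+af_*)<-\nu/2$ whenever $|a|$ is sufficiently large.*

*(d) For every $f\in H^\alpha$, the stationary solution with force $f+af_*$ is hyperbolic for all but finitely many $a\in\mathbb R$.*

*(e) The set $\mathcal N$ is closed and nowhere dense. Locally it is the zero set of a non-zero real-analytic function. It is null for every Gaussian measure on $H^\alpha$ whose Cameron–Martin space contains $f_*$.*

*An outline of the proof of Theorem 2.1:*

- A change of force changes the law of the path $u$ by a Cameron–Martin density, but leaves $J$ unchanged as a function of that path. Analyticity therefore follows from a spectral gap for the process formed by $u$ and a tangent $k$-plane.
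- The main obstacle to such a gap is that tangent planes can escape to high frequencies. We prove an exponential tail bound for the resulting logarithmic loss of volume (Lemmas 3.1–3.6).
- The operators $A$ and $L_u$ generate all off-diagonal matrix units. Together with a martingale argument, this separates the exponents (Lemmas 3.7–3.10).
- Separation of the exponents makes tangent planes contract toward one another on average, which yields the gap (Lemmas 3.11 and 3.12).
- A strong Kolmogorov force makes all exponents negative (Lemma 3.13). Hence no exponent can vanish identically on a line parallel to $f_*$.

## 3. Proof of the generic hyperbolicity theorem

Through Lemma 3.12 the force is fixed. Positive constants $c,C$ may depend on $\nu,\kappa,Q,f,k$, but not on the initial data or on the large parameter $R$.

We begin with a bound for the velocity. What matters is that $\int|u|_\sigma$ is of lower order than $R$, outside an event exponentially small in $R$.

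**Lemma 3.1.** *There are $\gamma_0<1$, $\sigma\in(2,s)$, and exponents $m_0$, $m=2m_0+6$ and $m_1\ge m$ with the following property. If $|u_0|_1^2\le R$ and $|u_0|_s\le R^m$, then outside an event of probability $Ce^{-cR}$,*
$$|u(1)|_1^2\le\gamma_0R,\quad \sup_{[0,1]}|u|_s\le R^{m_1},\quad\sup_{[1/2,1]}|u|_{s+1/2}\le R^{m_0},\quad\int_0^1|u|_\sigma\,dt\le R^{0.6}.$$

*Proof.* We may assume that $R$ is large. Apply Itô's formula to $e^{\nu t}|u|_1^2$, using $\langle B(u,u),Au\rangle=0$. By the exponential martingale inequality, with probability at least $1-e^{-cr}$,
$$e^{\nu t}|u(t)|_1^2+\frac\nu4\int_0^t|u|_2^2\le|u_0|_1^2+C+r,\qquad t\le1.$$
Taking $r$ to be a small multiple of $R$ gives the first bound.

The stochastic convolution $W_A$ is a Gaussian element of $C([0,1],H^{s+1/2})$. Its norm is therefore at most $\sqrt R$ outside an event of probability $Ce^{-cR}$. For $1\le r\le s$ we have $|B(u,u)|_{r-5/4}\le C|u|_r^2$. For $r'\le r+1/2$, the mild formula then gives
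$$|u(t)|_{r'}\le|e^{-\nu(t-t_0)A}(u-W_A)(t_0)|_{r'}+\sqrt R+C\Big(1+\sup_{[t_0,t]}|u|_r^2\Big).$$
Finitely many applications on shrinking time intervals produce $m_0$, without using $|u_0|_s$. Finitely many applications with $t_0=0$ produce $m_1$. Finally, interpolation gives $\int_0^1|u|_\sigma\le CR^{1/2+m_1(\sigma-2)/(s-2)}$, and we take $\sigma$ close to $2$. $\square$

The next lemma is a Girsanov coupling which alters a path on a time interval and leaves its future exactly unchanged. Let $u$ solve (1.1) from $u_0$. Let $t_1\le1$, and let $\rho\in C^1[0,t_1]$ satisfy $|\rho|\le1$ and $\rho(t_1)=0$. Extend $\rho$ by zero. For $z\in H^s$, solve on $[0,t_1]$
$$Z'=-\nu AZ-L_uZ-\rho B(Z,Z),\qquad Z(0)=z.\tag{3.1}$$

**Lemma 3.2.** *The path $u+\rho Z$ solves (1.1) from $u_0'=u_0+\rho(0)z$ with noise $W+\int h\,dt$, where $h=\rho'Q^{-1}Z$. Up to the first time $T_M$ at which $|u|_s\ge M$, the quantity $\sup|Z|_s^2+\int|Z|_\alpha^2$ is bounded in terms of $M$ and $|z|_s$ alone.*

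*Let $\tilde u$ be the solution from $u_0'$ obtained by setting $h=0$ after $T_M$, and let $N$ be a deterministic bound for the resulting $\int|h|^2$. For every Borel set $\mathcal A$ of paths,*
$$\mathbb P_{u_0'}(\mathcal A)^2\le e^N\,\mathbb P(\tilde u\in\mathcal A),\qquad \mathbb P(\tilde u\in\mathcal A)^2\le e^N\,\mathbb P_{u_0'}(\mathcal A).\tag{3.2}$$

*Proof.* The first assertion follows by substitution. The term $\rho B(Z,Z)$ drops out of the $H^1$ energy estimate, so $Z$ is bounded in $H^1$. The bootstrap of Lemma 3.1 bounds it in $H^s$. The integral bound follows from
$$\frac d{dt}|Z|_s^2+\nu|Z|_\alpha^2\le C(M^2+|Z|_s^2)|Z|_s^2.\tag{3.3}$$
Girsanov's theorem and the Cauchy–Schwarz inequality give (3.2). $\square$

We now turn to tangent planes. Let $\mathrm{Gr}_k$ be the Grassmannian of $k$-planes in $H$. A plane $\xi$ with orthonormal basis $v_1,\dots,v_k$ is identified with $\pm v_1\wedge\dots\wedge v_k$. Set
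$$D(\xi)=\sum_i|v_i|_1^2,$$
and let $\xi_t$ be the image plane $J_t\xi$. The sublevel sets of $D$ are compact. Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$, and put $\chi_N=\chi(A/N^2)$.

**Lemma 3.3.** *The following hold along any continuous path $u$ in $H^s$.*

*(i) For $t>r$, $J_{r,t}$ is compact and injective, and $\|J_{r,t}\|\le\exp(C\int_r^t|u|_\sigma)$.*

*(ii) If $D(\xi)<\infty$, then*
$$\Big|\frac d{dt}\log|J_t^{(k)}\xi|+\nu D(\xi_t)\Big|\le C|u|_\sigma,\qquad\frac d{dt}\log D(\xi_t)\le C|u|_\sigma.$$

*(iii) If $\int_r^t|u|_\sigma\le\epsilon\le1$, then $|J_{r,t}v|\ge e^{-4\nu N^2(t-r)}|\chi_Nv|-C\epsilon|v|$, uniformly in $N$.*

*(iv) Suppose $|u|_s\le M$ with $M\ge1$, and $0<t-r\le cM^{-2}$. Then $J_{r,t}$ has norm at most $C$ on $H^{-1}$, $H$ and $H^1$, and*
$$\|J_{r,t}\|_{H^{-1}\to H}\le C(t-r)^{-1/2},\qquad\|J_{r,t}-I\|_{H^j\to H^{j-1}}\le C(t-r)^{1/2}\quad(j=0,1).$$

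*Proof.* By incompressibility and Sobolev embedding,
$$|\langle L_uv,v\rangle|\le C|u|_\sigma|v|^2,\qquad|\langle L_uv,Av\rangle|=|\langle v\cdot\nabla\operatorname{curl}u,\operatorname{curl}v\rangle|\le C|u|_\sigma|v|_1^2.$$
On $H^{\otimes k}$, let $\mathbf A$ and $\mathbf L$ be the sums of the copies of $A$ and $L_u$ acting in each factor. Copies in different factors commute, so the same two bounds hold for $\mathbf A$ and $\mathbf L$. The first inequality of (ii) is now the energy identity. For the second, regard $\xi_t$ as a unit tensor, so that $D=\langle\mathbf A\xi_t,\xi_t\rangle$. Then
$$\tfrac12D'=-\nu(|\mathbf A\xi_t|^2-D^2)-\langle\mathbf L\xi_t,\mathbf A\xi_t\rangle+D\langle\mathbf L\xi_t,\xi_t\rangle\le C|u|_\sigma D.$$
Assertion (i) follows from the energy identity, parabolic smoothing, and (ii) with $k=1$.

The symbol of $\chi_N$ satisfies $|q|\,|\chi_N(q+p)-\chi_N(q)|\le C|p|$. Hence
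$$\|[\chi_N,L_u]\|\le C\sum_p|p||\hat u(p)|\le C|u|_\sigma.$$
For solutions of (1.3) this gives $\frac d{dt}|\chi_Nv|\ge-4\nu N^2|\chi_Nv|-C|u|_\sigma|v|$, and (iii) follows.

Assertion (iv) follows from Duhamel's formula and the bound $|L_uv|_{j-1}\le CM|v|_j$, valid for $|j|\le1$. $\square$

Noise at high frequencies can move part of a tangent vector to lower frequencies, where it decays more slowly. This mechanism was identified in [H-R] and [H-P-R-Y]. To treat all vectors of a plane at once, we need the transfer to have large rank.

**Lemma 3.4.** *Given an integer $d$ and $\eta\in(0,1)$, there is $c>0$ such that the following holds for all large $K$. If $|v|=1$ and $|v|_1\le K$, there is a $d$-dimensional space $\mathcal Z\subset H^s$ with*
$$|\chi_{\eta K}L_zv|\ge c|L_zv|+cK^{-s}|z|_s,\qquad z\in\mathcal Z.$$

*Proof.* Let $\mathcal V$ be the set of divergence-free fields $V$ on the unit disc with $\|V\|_{L^2}=1$ and $\|\nabla V\|_{L^2}^2\le2$. It is compact in $L^2$. For a test function $\phi$ on the disc, set
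$$G=\operatorname{div}(\nabla^\perp\phi\otimes V+V\otimes\nabla^\perp\phi),\qquad I(V,\phi)=\int_{|q|\le\eta}|q^\perp\cdot\hat G(q)|^2\,dq.$$

Any subdisc on which $V\not\equiv0$ supports some $\phi$ with $\operatorname{curl}G\ne0$. To see this, take $\phi=\phi_1e^{inq\cdot y}$ and pair $\operatorname{curl}G$ with $\phi_2e^{-inq\cdot y}$, where $\phi_1,\phi_2$ are test functions on the subdisc. Up to a unimodular constant, the result is
$$n^3|q|^2\int(V\cdot q)\phi_1\phi_2+O(n^2).$$
This is non-zero for suitable choices, and we take the real or imaginary part of $\phi$.

Using $d$ disjoint such subdiscs, we obtain a $d$-dimensional space $\Phi$ on which $\phi\mapsto\operatorname{curl}G$ is injective. Since $\hat G$ is entire, $I(V,\cdot)$ is positive definite on $\Phi$. This property is open in $V\in L^2$. Thus finitely many spaces $\Phi$ suffice for all $V\in\mathcal V$, with a uniform bound $I(V,\phi)\ge c\|\phi\|^2$. Here $\|\phi\|$ is the $L^2$ norm.

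Now average $\int_{\mathcal D}(2|v|^2-K^{-2}|\nabla v|^2)$ over all discs $\mathcal D\subset\mathbb T$ of radius $1/K$. For some disc, with center $y_0$, this integral is at least $cK^{-2}$. Hence $v(y_0+y/K)=bV(y)$ with $V\in\mathcal V$ and $b\ge c$.

Let $\mathcal Z$ consist of the fields $z(y)=(\nabla^\perp\phi)(K(y-y_0))$, $\phi\in\Phi$. Scaling gives $|L_zv|\le Cb\|\phi\|$, $|z|_s\le CK^s\|\phi\|$, and
$$|\chi_{\eta K}L_zv|^2\ge cb^2K^{-2}\sum_{|p|\le\eta K}|(p/K)^\perp\cdot\hat G(p/K)|^2.$$
The Lipschitz norm of $\hat G$ is at most $C\|\phi\|$, so these Riemann sums converge uniformly. For large $K$ the right side is at least $cb^2\|\phi\|^2$. $\square$

It follows that the frequency of a plane is quickly halved with high probability. Put $m_2=m_1+2$ and $M=R^{m_2}$.

**Lemma 3.5.** *There is $b>0$ such that the following holds for large $R$. Suppose $R^{0.9}\le K^2\le M$ and $D(\xi)\le K^2$. Set $\tau=bK^{-2}\log R$ and*
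$$\mathcal A=\Big\{\sup_{[0,\tau]}|u|_s\le M,\ \int_0^\tau|u|_\sigma\le R^{-0.1}\Big\}.$$
*Then $\mathbb P_{u_0}(\mathcal A\cap\{D(\xi_\tau)>K^2/4\})\le1/R$ for every $u_0$.*

*Proof.* Choose the parameters in the following order:
$$a=sm_2+2,\qquad t_1=R^{-2a}M^{-6},\qquad R^{-a'}=t_1^2R^{-a},\qquad b=10ka'/\nu.$$
Then choose $\eta\in(0,1)$ with $4\nu\eta^2b\le0.05$, and an integer $d\ge2ka'+4$. The numbers $a,a',b,\eta,d$ do not depend on $R$.

Fix a unit vector $v\in\xi$, and take $\mathcal Z$ from Lemma 3.4. Let $\mathcal A_v=\mathcal A\cap\{|J_\tau v|<R^{-a'}\}$. We claim that
$$\mathbb P_{u_0}(\mathcal A_v)\le CR^{-d/2}.\tag{3.4}$$

For $z\in\mathcal Z$ with $|z|_s\le1$, apply Lemma 3.2 with stopping level $2M$ and $\rho(t)=6t(t_1-t)/t_1$. Then $\int\rho=t_1^2$ and $|\rho'|\le6$. By (3.1) and (3.3), up to the stopping time,
$$|Z|_s\le C,\qquad|Z-z|_{s-1}\le Ct_1^{1/2},\qquad\int|h|^2\le C.$$
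Suppose that the resulting path $\tilde u^z$ lies in $\mathcal A_v$. Since $|\rho Z|_s<M$, the control is never stopped. Thus $\tilde u^z=u+\rho Z$, and $\tilde u^z=u$ after time $t_1$. The linearization $\tilde J$ along $\tilde u^z$ satisfies
$$\tilde J_\tau v=J_\tau v-J_{t_1,\tau}\int_0^{t_1}\rho(r)J_{r,t_1}L_{Z(r)}\tilde J_rv\,dr.$$
Write
$$J_{r,t_1}L_Z\tilde J_rv-L_zv=(J_{r,t_1}-I)L_zv+J_{r,t_1}L_{Z-z}\tilde J_rv+J_{r,t_1}L_z(\tilde J_r-I)v.$$
By Lemma 3.3(iv) and $H^{s-1}\subset L^\infty$, each term has $H^{-1}$ norm at most $CKt_1^{1/2}$. Parts (i) and (iv) of that lemma also give $\|J_{t_1,\tau}\|_{H^{-1}\to H}\le CM$. Therefore
$$|\tilde J_\tau v-J_\tau v+t_1^2J_{t_1,\tau}L_zv|\le t_1^2R^{-a}.\tag{3.5}$$
On the other hand, Lemmas 3.3(iii) and 3.4 give, for all $z'\in\mathcal Z$,
$$|J_{t_1,\tau}L_{z'}v|\ge R^{-0.05}|\chi_{\eta K}L_{z'}v|-CR^{-0.1}|L_{z'}v|\ge R^{1-a}|z'|_s.\tag{3.6}$$
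For a fixed noise path, (3.5) and (3.6) show that $\{z:\tilde u^z\in\mathcal A_v\}$ has diameter at most $4/R$. Averaging the first inequality of (3.2) over the unit ball of $\mathcal Z$ proves (3.4).

The unit sphere of $\xi$ has an $R^{-a'}/4$-net with at most $CR^{ka'}$ points, and $\|J_\tau\|\le2$ on $\mathcal A$. So, on $\mathcal A$ and outside an event of probability $1/R$, we have $|J_\tau v|\ge R^{-a'}|v|/2$ for all $v\in\xi$. Lemma 3.3(ii) then gives
$$\tfrac12\nu\tau D(\xi_\tau)\le\nu\int_0^\tau D(\xi_t)\,dt\le ka'\log R+C.$$
By the choice of $b$, this implies $D(\xi_\tau)\le K^2/4$. $\square$

We can now control the Feller chain $X_n=(u(n),\xi_n)$ on $H^s\times\mathrm{Gr}_k$. For $x=(u,\xi)$ put
$$\ell(x)=1+|u|_1^2+(|u|_s+D(\xi))^{1/m},\qquad S_n=\int_0^n\big(|u|_\sigma+D(\xi_t)\big)\,dt.$$
We allow $k=0$; then $D=0$ and $\Lambda_0=0$, and we write $\ell_0(u)$ for $\ell$. By Lemma 3.3,
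$$\big|\log|J_n^{(k)}\xi|\big|+\log^+\|J_n\|\le CS_n.\tag{3.7}$$

**Lemma 3.6.** *There are $\gamma<1$ and $\epsilon_0,\delta_0>0$ such that, for $\ell(x)<\infty$, $n\ge1$ and $0<\delta\le\delta_0$,*
$$\mathbb E_xe^{\delta(\ell(X_n)+\epsilon_0S_n)}\le e^{\delta(\gamma\ell(x)+Cn)},\qquad\mathbb E_xe^{\delta\ell(X_n)}\le e^{\delta(\gamma^n\ell(x)+C)}.\tag{3.8}$$
*As $x$ ranges over a sublevel set of $\ell$, the laws of $X_1$ are tight.*

*Proof.* Let $R\ge\ell(x)$ be large. We first show that
$$\mathbb P_x\Big(\int_0^1D(\xi_t)\,dt\ge R\Big)\le Ce^{-cR}.\tag{3.9}$$
Let $T$ be the first time at which $t=1$, or $|u|_s=2R^{m_1}$, or $\int_0^t|u|_\sigma=2R^{0.6}$, or $\int_0^tD=R$. Before $T$, the function $D$ grows by at most a constant factor in time $R^{-m_1}$. Hence $D\le C(R^m+R^{m_1+1})\le M$ on $[0,T]$.

Divide $[0,T]$ into steps. At the start of a step put $K^2=\max(D,R^{0.9})$. End the step after time $bK^{-2}\log R$, or when the integral of $|u|_\sigma$ over the step reaches $R^{-0.1}$, or at $T$, whichever comes first. Each step contributes at most $2b\log R$ to $\int D$.

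Say that a step *fails* if it has full length and ends with $D>K^2/4$. By Lemma 3.5 and the strong Markov property, the conditional probability of failure is at most $1/R$. The other steps are of three kinds.

- At most $2R^{0.7}+1$ steps do not have full length.
- At most $R^{0.9}$ steps have full length and $K^2\le4R^{0.9}$.
- Each remaining step lowers $\log K^2$ by at least $\log4$. Initially $\log K^2\le m\log R$, and its total increase is at most $CR^{0.6}$ by Lemma 3.3(ii). So there are at most $CR^{0.6}$ such steps.

If $\int_0^TD=R$, there are at least $n=\lfloor R/(2b\log R)\rfloor$ steps, and at least half of the first $n$ fail. This has probability at most $2^nR^{-n/2}\le e^{-cR}$. Together with Lemma 3.1, this proves (3.9).

Outside the exceptional events, the same growth bound on $[1/2,1]$ gives $D(\xi_1)\le CR^{m_0+1}$. Thus, with probability at least $1-Ce^{-cR}$,
$$S_1\le2R,\qquad|u(1)|_{s+1/2}+D(\xi_1)\le R^{m_0+3},\qquad\ell(X_1)\le1+\gamma_0R+\sqrt R.$$
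This proves tightness. For suitable $\gamma<1$ and $\epsilon_0>0$, it also gives
$$\mathbb P_x(\ell(X_1)+\epsilon_0S_1>\gamma R)\le Ce^{-cR}\qquad\text{for all }R\ge\ell(x).$$
Integration yields (3.8) for $n=1$ and a small $\delta_0$. Jensen's inequality extends it to $\delta\le\delta_0$, and the Markov property to all $n$. $\square$

Let $\mathcal G$ be the semigroup generated by the operators $e^{-t(\nu A+L_V)}$, where $t>0$ and $V\in H$ is a trigonometric polynomial. Its elements are the operators $J_t$ along piecewise constant paths with such values. We call $t$ the duration of the element. The next lemma shows that the random cocycle approximates each of them.

**Lemma 3.7.** *(i) The velocity has a unique invariant law $\mu$. Let $V=\ell_0$, or $V=e^{\delta\ell_0}$ with $0<\delta\le\delta_0$. Then $\mu(V)<\infty$, and for $|\phi|\le V$,*
$$|\mathbb E_{u_0}\phi(u(n))-\mu(\phi)|\le Ce^{-cn}V(u_0).$$

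*(ii) Let $g\in\mathcal G$ have duration $t$, and let $O$ be a Borel set with $\mu(O)>0$. Then $\mathbb P_{u_0}(\|J_t-g\|<\epsilon,\ u(t)\in O)>0$ for all $u_0\in H^s$ and $\epsilon>0$.*

*Proof.* (i) Let $u_0,u_0'$ lie in a bounded subset of $H^s$. By Lemma 3.1, we may choose a stopping level that is reached by time $1$ with probability at most $1/2$. Lemma 3.2, with $\rho(t)=1-t$ and $z=u_0'-u_0$, gives
$$\mathbb P_{u_0}(u(1)\in O)\le\tfrac12+C\,\mathbb P_{u_0'}(u(1)\in O)^{1/2}$$
for all Borel sets $O$. So on each sublevel set of $V$, the transition probabilities are at total variation distance at most $1-c$. By (3.8), $\mathbb E_{u_0}V(u(1))\le\gamma V(u_0)+C$. These are the two hypotheses of Harris's theorem ([H-M-S], Theorem 1.5), whose conclusion is (i).

(ii) By continuity of stationary paths, there is $M_1$ with the following property. For every small $t_1$, some initial point gives positive probability to
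$$\{u(t_1)\in O,\ \textstyle\sup_{[0,t_1]}|u|_s<M_1\}.$$
By Lemma 3.2, the same is true from every point of the unit ball of $H^s$, with a larger bound $M_2$ that does not depend on $t_1$.

The stochastic convolution has full support among continuous $H^s$-valued paths starting at $0$. By the mild formula and continuous dependence, $u$ has full support among such paths starting at $u_0$. So, with positive probability, $u$ is close in $L^2(0,t-t_1;H^s)$ to the path defining $g$, and $|u(t-t_1)|_s<1$.

By the energy estimate, $J_t$ depends norm-continuously on the path in $L^2(0,t;H^s)$. Take $t_1$ small and use the Markov property. $\square$

We next show that $\mathcal G$ satisfies no non-trivial homogeneous polynomial identity. A related Lie algebra computation for Galerkin truncations is in [B-P]. Here the grading by the Laplacian does most of the work.

**Lemma 3.8.** *If $\psi,\psi'\in H^{\otimes d}$ and $\langle\psi',g^{\otimes d}\psi\rangle=0$ for all $g\in\mathcal G$, then $\langle\psi',T^{\otimes d}\psi\rangle=0$ for every bounded operator $T$ on $H$.*

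*Proof.* Let $\mathcal H$ be the closed complex span of the tensors $g^{\otimes d}\psi$. It contains $\psi$, and it is invariant under the self-adjoint operators $e^{-t\mathbf A}$. So the algebraic sum $\mathcal H_0$ of its intersections with the eigenspaces of $\mathbf A$ is dense in it. This sum consists of all tensors in $\mathcal H$ with finitely many Fourier modes.

Let $\mathfrak g$ be the Lie algebra of those operators on trigonometric polynomials whose action on tensors by the Leibniz rule preserves $\mathcal H_0$. Differentiation at $t=0$ shows that $\mathfrak g$ contains $A$ and every $L_V$. Since $\mathcal H_0$ is graded, $\mathfrak g$ also contains the part of $L_V$ that shifts the eigenvalue of $A$ by any prescribed amount.

Define $e_p$ by $\operatorname{curl}e_p=e^{ip\cdot x}$. Then
$$L_{e_l}e_p=c(l,p)e_{p+l},\qquad c(l,p)=(l_1p_2-l_2p_1)(|l|^{-2}-|p|^{-2}).$$
The shift of eigenvalue is $2p\cdot l+|l|^2$. So $\mathfrak g$ contains the restriction of $L_{e_l}$ to the modes on any line perpendicular to $l$.

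Let $q=p+h$ with $h_1h_2\ne0$, and put $l=(h_1,0)$ and $l'=(0,h_2)$. Assume that $p,q,p+l,p+l'$ are non-zero. Restrict $L_{e_l}$ to the vertical line through $p$, and $L_{e_{l'}}$ to the horizontal line through $p$. Their commutator is, up to sign, $\Theta(p,q)E_{qp}$, where $E_{qp}$ is the matrix unit taking $e_p$ to $e_q$, and
$$\Theta(p,q)=c(l,p)c(l',p+l)-c(l',p)c(l,p+l').$$

Regard $\Theta$ as a rational function. Fix either $p\ne0$ or $q\ne0$, and let $h\to0$ in a generic direction. Then
$$\Theta=p_1/h_1-p_2/h_2+O(1),$$
which is unbounded. So neither $\Theta(p,\cdot)$ nor $\Theta(\cdot,q)$ vanishes identically. A non-zero polynomial cannot vanish on the whole lattice. Given distinct non-zero modes $p,p'$, we can therefore choose a mode $q$ with $E_{qp},E_{p'q}\in\mathfrak g$. Their commutator is $E_{p'p}$.

Exponentiating these nilpotent operators, we see that $\mathcal H_0$ is invariant under the special linear group of any finite set of modes. The determinant can be adjusted on an unused mode, and invertible matrices are dense. Hence $(\Pi_NT\Pi_N)^{\otimes d}\psi_0\in\mathcal H$ for $\psi_0\in\mathcal H_0$ and all large Fourier truncations $\Pi_N$. Passing to limits gives $T^{\otimes d}\mathcal H\subset\mathcal H$. $\square$

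Let $\mathbf P$ be the projective space of $\wedge^kH$, with the sine of the angle as its metric $d$. The middle step of the next proof is the argument of Gol'dsheid and Margulis [G-M].

**Lemma 3.9.** *There is a countable set $\mathcal T\subset\mathbf P$, with dense linear span, which has the following property. For every probability measure $\mathsf m$ on $\mathbf P$, every $\zeta_0\in\mathcal T$ and every $\epsilon>0$, some $g\in\mathcal G$ satisfies*
$$\mathsf m\{\zeta:\ g^{(k)*}\zeta\ne0,\ d(g^{(k)*}\zeta,\zeta_0)<\epsilon\}>1-\epsilon.\tag{3.10}$$

*Proof.* The operators $T^{(k)}$ with $T$ of rank $k$ include all matrix units of $\wedge^kH$. By Lemma 3.8, the orbit of any non-zero vector under $\mathcal G^{(k)}$, or under its adjoint, therefore has dense span.

Let $\mathcal S$ be the norm closure of $\mathbb R\mathcal G^{(k)}$. We claim that it contains an operator of rank one. It contains a non-zero operator of finite rank, namely the normalized limit of the heat semigroup. Choose a non-zero $N\in\mathcal S$ of minimal rank, with range $V$.

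Consider the closure of $\{Ng|_V:g\in\mathcal S\}$. It is a semigroup, and by minimality each of its non-zero elements is invertible. Its elements of determinant $\pm1$ thus form a compact subsemigroup of $GL(V)$, hence a compact group. So all the maps $Ng|_V$ are conformal for one inner product on $V$.

Suppose $v,w\in V$ are orthonormal for that inner product. Then $Ng^{(k)}v$ and $Ng^{(k)}w$ are orthogonal and of equal length for all $g\in\mathcal G$. These are linear conditions on $g^{\otimes2k}$, so by Lemma 3.8 they persist for every bounded $T$. They fail when $T$ has rank $k$ and $NT^{(k)}v\ne0$. This proves the claim. Write $N=\langle\psi',\cdot\rangle\psi$.

Next we find $g_1\in\mathcal G$ with $\mathsf m\{\zeta\perp g_1^{(k)}\psi\}<\epsilon$. By the first paragraph, there are finitely many elements $g$ such that, outside a set of measure less than $\epsilon$, each $\zeta$ has $\langle\zeta,g^{(k)}\psi\rangle\ne0$ for one of them. Concatenate all their factors, and let the durations of the factors vary. The matrix coefficient is real-analytic in the positive durations, and continuous up to duration zero. For each such $\zeta$ it is not identically zero, so it is non-zero almost everywhere. Fubini's theorem provides $g_1$.

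Let $\mathcal T$ be a countable subset of $\{g_2^{(k)*}\psi':g_2\in\mathcal G\}\setminus\{0\}$ with dense span. The adjoint of $g_1^{(k)}Ng_2^{(k)}$ maps $\zeta$ to $\langle g_1^{(k)}\psi,\zeta\rangle g_2^{(k)*}\psi'$. Approximating $N$ by elements of $\mathbb R\mathcal G^{(k)}$ gives (3.10). $\square$

We now adapt the martingale method of Guivarc'h and Raugi [G-R].

**Lemma 3.10.** *Each $\Lambda_k$ is finite, and $\lambda_k>\lambda_{k+1}$. Every invariant law $\pi$ of $(X_n)$ with $\pi(\ell)<\infty$ satisfies $\mathbb E_\pi\log|J_1^{(k)}\xi|=\Lambda_k$.*

*Proof.* Finiteness follows from (3.7) and (3.8), applied to a fixed smooth plane.

*Step 1: compactness.* Let $j$ be the last index with $\lambda_j=\lambda_k$. Take the splitting $E\oplus F$ of Theorem 1.1, with projection $\Pi_E$ onto $E$. Put $M_n=J_n^{(k)}/\|J_n^{(k)}\|$. The difference $J_n^{(k)}-(J_n\Pi_E)^{(k)}$ has growth rate at most
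$$\max_{i<k}\,[\Lambda_i+(k-i)\lambda_{j+1}]<\Lambda_k.$$
Hence $(M_n)$ is relatively compact in norm along any sequence of times at which $E(\theta_n\omega)$ stays in a compact subset of $\mathrm{Gr}_j$.

*Step 2: a martingale.* The space $F(\omega)$ depends only on $\omega|_{[0,\infty)}$, and $J_t^*$ maps $F(\theta_t\omega)^\perp$ bijectively onto $F(\omega)^\perp$. Consider the random probability measures on the projective space of $\wedge^kF(\omega)^\perp$ that depend only on $\omega|_{[0,\infty)}$. The fibers are compact, so these measures form a weak-$*$ compact convex set. By the Markov–Kakutani theorem, one of them satisfies
$$\mathsf m_\omega=J_t^{(k)*}\mathsf m_{\theta_t\omega}\quad\text{almost surely, for each }t\ge0.$$

Put $\bar{\mathsf m}_u=\mathbb E[\mathsf m_\omega\mid\omega(0)=u]$, and let $\mathcal F_t$ be generated by $\omega|_{[0,t]}$. Let $\phi$ range over a countable measure-determining family of bounded Lipschitz functions on $\mathbf P$. By the Markov property,
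$$N_t:=(J_t^{(k)*}\bar{\mathsf m}_{\omega(t)})(\phi)=\mathbb E[\mathsf m_\omega(\phi)\mid\mathcal F_t].$$
Martingale convergence, and dominated convergence for conditional expectations along a filtration, give for each fixed $t$
$$N_n\to\mathsf m_\omega(\phi),\qquad\mathbb E\big[|N_{n+t}-N_n|\ \big|\ \mathcal F_n\big]\to0\quad\text{almost surely}.\tag{3.11}$$

*Step 3: the limits have rank one.* Fix $\zeta_0\in\mathcal T$ and a rational $\epsilon>0$. Apply Lemma 3.9 to a measure $\mathsf m$ in the support of the $\mu$-law of $\bar{\mathsf m}_u$. Condition (3.10) is open in $(g,\mathsf m)$. By Lemma 3.7(ii), there is thus a time $t$ such that, from every $u_0$, the following has positive probability: the measure $J_t^{(k)*}\bar{\mathsf m}_{u(t)}$ gives mass greater than $1-\epsilon$ to the $\epsilon$-ball about $\zeta_0$.

Choose $\Omega_1\subset\Omega$ of positive measure on which $E(\omega)$ lies in a compact set, and on which each of these countably many probabilities, evaluated at $u_0=\omega(0)$, has a positive lower bound. Call $n$ *good* if $\theta_n\omega\in\Omega_1$.

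Suppose that $M_n\to M_\infty$ along a sequence of good times, and that $M_\infty^*\zeta_0\ne0$. For small $\epsilon$ and large $n$ in the sequence, $N_{n+t}$ is within $O(\epsilon)$ of $\phi(M_\infty^*\zeta_0)$ with conditional probability bounded below. By (3.11), letting $\epsilon\to0$, we get $\mathsf m_\omega(\phi)=\phi(M_\infty^*\zeta_0)$.

Since $\mathcal T$ has dense span, $\mathsf m_\omega$ is a point mass at some $\zeta(\omega)$, and every such $M_\infty^*$ has range $\zeta(\omega)$. Consequently, along good times and for every $\xi$,
$$\frac{\mathsf s_{k+1}(J_n)}{\mathsf s_k(J_n)}\to0,\qquad|M_n\xi|\to|\langle\zeta(\omega),\xi\rangle|.\tag{3.12}$$
Also, $\bar{\mathsf m}_u=\mathbb E_u[J_t^{(k)*}\bar{\mathsf m}_{u(t)}]$ is the conditional law of $\zeta$. For $\mu$-almost every $u$ its support contains $\mathcal T$. For such $u$,
$$\mathbb P_u(\langle\zeta,\xi\rangle\ne0)>0\qquad\text{for all }\xi.$$

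*Step 4: conclusion.* By ergodic decomposition we may assume that $\pi$ is ergodic. In its two-sided stationary extension, the event $\langle\zeta,\xi\rangle\ne0$ is invariant and has positive probability. So it has probability one. By (3.12) and Birkhoff's theorem, $\mathbb E_\pi\log|J_1^{(k)}\xi|=\Lambda_k$.

Now let the chain carry three planes $\xi^-,\xi,\xi^+$, of dimensions $k-1,k,k+1$. Lemma 3.6 and the Krylov–Bogoliubov argument give an ergodic invariant law under which all three functions $\ell$ are integrable. The quantities
$$\Psi_n=\log|J_n^{(k-1)}\xi^-|+\log|J_n^{(k+1)}\xi^+|-2\log|J_n^{(k)}\xi|$$
are Birkhoff sums of a function with mean $\lambda_{k+1}-\lambda_k$. By (3.12),
$$\Psi_n\le\log\frac{\mathsf s_{k+1}(J_n)}{\mathsf s_k(J_n)}-2\log|M_n\xi|\to-\infty$$
along good times. Atkinson's theorem [At] says that, for an integrable function of mean zero, almost every point of a given set returns to it infinitely often with Birkhoff sum in $[-1,1]$. So the mean is not zero. $\square$

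The last assertion of Lemma 3.10 gives convergence that is uniform in the initial state.

**Lemma 3.11.** *For each $\epsilon>0$ there is $C_\epsilon$ such that, for all $n$ and all $x=(u,\xi)$ with $\ell(x)<\infty$,*
$$n(\Lambda_k-\epsilon)-C_\epsilon\ell(x)\le\mathbb E_x\log|J_n^{(k)}\xi|\le\mathbb E_x\log\|J_n^{(k)}\|\le n(\Lambda_k+\epsilon)+C_\epsilon\ell_0(u).$$

*Proof.* Choose $N$ so that $u\mapsto\mathbb E_u\log\|J_N^{(k)}\|$ has $\mu$-mean at most $N(\Lambda_k+\epsilon)$. By (3.7) and (3.8), this function is bounded in modulus by $C_N\ell_0$. Subadditivity over blocks of length $N$, together with Lemma 3.7(i), gives the upper bound.

Suppose that the lower bound fails with $C_\epsilon=i$ at $(x_i,n_i)$, for each $i\ge1$. The expectation is at least $-C(n_i+\ell(x_i))$, so $\ell(x_i)/n_i\to0$. Let $\pi_i$ be the average of the laws of $X_0,\dots,X_{n_i-1}$ started at $x_i$. By (3.8), $\ell(X_j)$ is at most $\gamma^j\ell(x_i)$ plus a variable with a uniformly bounded exponential moment. Hence
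$$\sup_i\pi_i(\ell)<\infty,\qquad\lim_{R\to\infty}\limsup_i\pi_i(\ell\,1_{\ell>R})=0.\tag{3.13}$$
One step of the chain changes $\pi_i$ by $o(1)$ in total variation, and by Lemma 3.6 it produces a tight family. So a subsequence converges to an invariant law $\pi$ with $\pi(\ell)<\infty$.

The function $\Gamma(x)=\mathbb E_x\log|J_1^{(k)}\xi|$ satisfies $|\Gamma|\le C\ell$. It is continuous on each closed set $\{\ell\le R\}$, by pathwise continuity and uniform integrability. Tietze's extension theorem and (3.13) give $\pi_i(\Gamma)\to\pi(\Gamma)=\Lambda_k$ along the subsequence. But $\pi_i(\Gamma)<\Lambda_k-\epsilon$, a contradiction. $\square$

The spectral gap now follows by a weighted version of Le Page's argument [Le]. Write $\bar\ell=\ell(u,\xi)+\ell(u,\xi')$. For $\beta,\delta>0$, let $\mathcal B$ be the Banach space of complex Borel functions on $\{\ell<\infty\}$ with finite norm
$$\|\phi\|=\sup e^{-2\delta\ell}|\phi|+[\phi],\qquad[\phi]=\sup_{u,\ \xi\ne\xi'}\frac{|\phi(u,\xi)-\phi(u,\xi')|}{d(\xi,\xi')^\beta e^{\delta\bar\ell}}.$$
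For a square-integrable functional $\mathcal E$ of the noise on $[0,1]$, set
$$P[\mathcal E]\phi(x)=\mathbb E_x[\mathcal E\,\phi(X_1)],\qquad\Gamma[\mathcal E](x)=\mathbb E_x[\mathcal E\log|J_1^{(k)}\xi|].$$

**Lemma 3.12.** *For suitable $\beta$ and $\delta$, the linear maps $\mathcal E\mapsto P[\mathcal E]\in L(\mathcal B)$ and $\mathcal E\mapsto\Gamma[\mathcal E]\in\mathcal B$ are bounded on $L^2$. The transition operator $P=P[1]$ has spectral radius less than $1$ on $\mathcal B$ modulo constants.*

*Proof.* The product of the two largest singular values of $J_n^{(k)}$ is $\|J_n^{(k-1)}\|\,\|J_n^{(k+1)}\|$. Hence $d(\xi_n,\xi_n')\le e^{F_n}d(\xi,\xi')$, where
$$F_n=\log\frac{\|J_n^{(k-1)}\|\,\|J_n^{(k+1)}\|}{|J_n^{(k)}\xi|\,|J_n^{(k)}\xi'|}\le C_1(S_n+S_n').$$
Here $S_n'$ is the functional $S_n$ for $\xi'$. By Lemmas 3.10 and 3.11, $\mathbb EF_n\le-cn+C_2\bar\ell$.

Let $\bar\ell_n$ be the value of $\bar\ell$ at time $n$. Fix a large $K\ge\max(C_1/\epsilon_0,\,C_2/(1-\gamma))$, and put
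$$G_n=F_n+K(\bar\ell_n-\bar\ell),\qquad\beta_0=\delta_0/2K.$$
By (3.8) and the Cauchy–Schwarz inequality,
$$\mathbb EG_n\le-cn+CK,\qquad\mathbb Ee^{\beta_0G_n}\le\exp\big(\tfrac12\delta_0(Cn-(1-\gamma)\bar\ell)\big).$$
Fix $n$ so that $\mathbb EG_n\le-1$. Then fix $R$ so that the second bound is at most $1/2$ when $\bar\ell>R$.

If $\bar\ell>R$, Jensen's inequality gives $\mathbb Ee^{\beta G_n}\le2^{-\beta/\beta_0}$ for $\beta\le\beta_0$.

If $\bar\ell\le R$, then $G_n$ has a uniformly bounded second moment. For its negative part, apply (3.7) and (3.8) to fixed smooth planes of dimensions $k\pm1$. Taylor's formula then gives $\mathbb Ee^{\beta G_n}\le1-\beta+C\beta^2$ for $\beta\le\beta_0/2$.

Choose $\beta$ small, and set $\delta=K\beta\le\delta_0/4$. Then $\mathbb Ee^{\beta G_n}\le1-c$ in both cases, so
$$[P^n\phi]\le(1-c)[\phi].\tag{3.14}$$

Boundedness of $\mathcal E\mapsto P[\mathcal E]$ follows from the bound on $F_1$, from (3.8), and from the Cauchy–Schwarz inequality. For $\Gamma[\mathcal E]$ use, in addition, (3.7) and its consequence
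$$\big|\log|J_1^{(k)}\xi|-\log|J_1^{(k)}\xi'|\big|\le\log\big(1+2d(\xi,\xi')e^{C(S_1+S_1')}\big)\le C_\beta\,d(\xi,\xi')^\beta e^{\delta\epsilon_0(S_1+S_1')}.$$
The last inequality holds because $K$ is large.

Since $[P\phi]\le C[\phi]$, (3.14) gives $[P^j\phi]\le Ce^{-cj}[\phi]$ for all $j$. Let $\|\phi\|\le1$, fix a smooth plane $\xi_*$, and put $\psi_j(u)=P^j\phi(u,\xi_*)$. Then
$$|\psi_j|\le Ce^{2\delta\ell_0},\qquad|P^j\phi-\psi_j|\le Ce^{-cj}e^{2\delta\ell}.$$
Apply $P^j$ once more, and use (3.8) and Lemma 3.7(i). We obtain $\|P^{2j}\phi-\mu(\psi_j)\|\le Ce^{-cj}$, which proves the lemma. $\square$

The last lemma supplies the starting point for analytic continuation. It uses the energy–enstrophy form exploited by Marchioro [Ma]. It also uses the spectral approach to enhanced dissipation of [C-K-R-Z], which was applied to Kolmogorov flows in [L-X]. The absence of eigenvalues in Step 2 is due to Lin and Xu [L-X]; we include a proof.

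**Lemma 3.13.** *If $\kappa>1$ and $f\in H^\alpha$, then $\lambda_1(f+af_*)<-\nu/2$ for all large $|a|$.*

*Proof.* Constants in this proof do not depend on $a$.

*Step 1: a conserved norm.* Let $\Pi_1$ be the projection onto $\ker(A-1)$. Since $\kappa>1$, this space is spanned by $(\sin x_2,0)$ and $(\cos x_2,0)$. Give $H^1$ the equivalent inner product
$$[v,v']=\langle(A-1+\Pi_1)v,v'\rangle,$$
with norm $\|\cdot\|$. Let $e\in\ker(A-1)$. Replacing $v$ by $v+e$ in the identity $\langle(A-1)v,B(v,v)\rangle=0$ gives $\langle(A-1)v,L_ev\rangle=0$. Also $\Pi_1L_ev=0$, because $v_2$ has zero mean in $x_1$. Thus $L_e$ is skew for $[\cdot,\cdot]$.

Write the stationary solution as $u=(a/\nu)f_*+w$, and put $w^\perp=w-\Pi_1w$. Itô's formula for $\langle(A-1)w,w\rangle$ does not involve $a$, and it gives $\mathbb E|w^\perp|_2^2\le C$. The drift of $\Pi_1w$ is $-\nu\Pi_1w-\Pi_1B(w^\perp,w^\perp)+\Pi_1f$. Hence $\mathbb E|w|_2\le C$ as well.

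*Step 2: averaging.* Write $v=v^0+v^{\ne}$, where $v^0$ is the mean of $v$ in $x_1$. For $v=\nabla^\perp\psi$ we have
$$\operatorname{curl}L_{f_*}v=\sin x_2\,\partial_1(\Delta\psi+\psi).$$
So $T_r=e^{-rL_{f_*}}$ is a unitary group for $[\cdot,\cdot]$. It preserves this decomposition and is bounded on $H^3$ for bounded $r$.

We claim that it has no eigenvector with $v^0=0$. Otherwise, a Fourier component in $x_1$ gives a non-zero periodic function $\psi(y)\in H^2$, a real $c$, and $|p_1|>1$, such that
$$(c-\sin y)\big(\psi''-(p_1^2-1)\psi\big)=c\psi.$$
This is impossible for $c=0$, and by symmetry we may take $c>0$. Since $\psi''\in L^2$, $\psi$ vanishes wherever $\sin y=c$. Divide by $c-\sin y$, multiply by $\bar\psi$, and integrate over $\{\sin y<c\}$. This gives
$$\int\big(|\psi'|^2+(p_1^2-1)|\psi|^2\big)\le0,$$
so $\psi=0$ on that set. If $c<1$, then $\psi=\psi'=0$ at an endpoint $y_0$ of the remaining interval, and $|\psi''|\le C|\psi|/|y-y_0|$ near $y_0$. Gronwall's inequality and uniqueness for the differential equation give $\psi\equiv0$. The claim follows.

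Let $\Pi_*$ be the projection onto finitely many Fourier modes with $p_1\ne0$. On a subspace without eigenvectors, time averages of a compact operator tend to zero in norm (the RAGE theorem). Thus
$$\bar\Pi_R=\frac1R\int_0^RT_{-r}\Pi_*T_r\,dr\to0\qquad\text{as }R\to\infty.$$
The symmetric operator $G=\int_0^R(1-r/R)T_{-r}\Pi_*T_r\,dr$ maps $H^1$ boundedly into $H^3$. Integration by parts in $r$ gives
$$2[Gv,L_{f_*}v]=\|\Pi_*v\|^2-[\bar\Pi_Rv,v].\tag{3.15}$$

*Step 3: conclusion.* Suppose $\lambda_1\ge-\nu/2$. Along a typical stationary path, take a solution $v$ of (1.3) with $v(0)\in H^1$ and growth rate $\lambda_1$. Put $\hat v=v/\|v\|$. Then
$$\frac d{dt}\log\|v\|=-\nu[A\hat v,\hat v]-[L_{w^\perp}\hat v,\hat v].$$
After cancellation of the transport term,
$$|[L_wv,v']+[L_wv',v]|\le C|w|_2\big(|v|_{3/2}|v'|_1+|v|_1|v'|_{3/2}\big).$$
Moreover $[L_wv^0,v^0]=0$, since only $w^0$ contributes and parallel shears do not interact. Hence, by interpolation,
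$$|[L_{w^\perp}\hat v,\hat v]|\le C|w^\perp|_2\,|\hat v|_2^{1/2}\,\|\hat v^{\ne}\|^{1/2}.$$

Let $\mathrm{Av}$ denote the average over a long time interval, and put $I=\mathrm{Av}[A\hat v,\hat v]$. Then $I\ge1$, and $I$ is comparable to $\mathrm{Av}|\hat v|_2^2$. Birkhoff's theorem and Hölder's inequality give
$$\nu I\le\tfrac34\nu+CI^{1/4}\big(\mathrm{Av}\|\hat v^{\ne}\|^2\big)^{1/4}.$$
Therefore $I\le C$ and $\mathrm{Av}\|\hat v^{\ne}\|^2\ge c$. We can thus fix $\Pi_*$ and $c_1>0$, independently of $a$, with $\mathrm{Av}\|\Pi_*\hat v\|^2\ge2c_1$. Fix $R$ with $\|\bar\Pi_R\|\le c_1$. By (3.15),
$$\frac d{dt}[G\hat v,\hat v]=-\frac a\nu\big(\|\Pi_*\hat v\|^2-[\bar\Pi_R\hat v,\hat v]\big)+O\big(|w|_2+|w^\perp|_2^2+|\hat v|_2^2\big).$$
The function $[G\hat v,\hat v]$ is bounded, so averaging gives $c_1|a|/\nu\le C$. $\square$

**Proof of Theorem 2.1.** Assertions (a) and (c) are contained in Lemmas 3.10 and 3.13.

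To prove (b), fix $f$ and $k$. For $g$ in the complexification of $H^\alpha$, put $h=Q^{-1}g$ and
$$\mathcal E_g=\exp\big(\langle h,W(1)\rangle-\tfrac12\langle h,h\rangle\big),$$
with the pairings extended bilinearly. The map $g\mapsto\mathcal E_g$ is holomorphic into $L^2$, and $\mathbb E\mathcal E_g=1$. By Lemma 3.12, $P_g=P[\mathcal E_g]$ and $\Gamma_g=\Gamma[\mathcal E_g]$ are holomorphic in $g$. Also $P_g1=1$.

For small $g$, the spectral radius of $P_g$ modulo constants remains below $1$. So $1$ is a simple isolated eigenvalue, and its Riesz projection $\phi\mapsto\pi_g(\phi)1$ is holomorphic in $g$. The powers of $P_g$ converge to this projection.

For real $g$, the Cameron–Martin formula identifies $P_g$ with the transition operator for the force $f+g$, and $\Gamma_g$ with the expected one-step logarithmic growth of volume. Hence, for any $x$ with $\ell(x)<\infty$,
$$\frac1n\mathbb E_x^{f+g}\log|J_n^{(k)}\xi|=\frac1n\sum_{j<n}P_g^j\Gamma_g(x)\to\pi_g(\Gamma_g).$$
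Lemma 3.11, applied to the force $f+g$, identifies the limit as $\Lambda_k(f+g)$. So $\Lambda_k$ is real-analytic, and therefore so is $\lambda_k=\Lambda_k-\Lambda_{k-1}$.

For (d), note that by (c) all exceptional amplitudes lie in a compact interval. The open sets $\{a:\lambda_k(f+af_*)<0\}$ increase with $k$ and cover this interval. So only finitely many exponents can vanish there. By (b) and (c), each of them is analytic on $\mathbb R$ and not identically zero. Each thus has finitely many zeros in the interval.

For (e), given $f$, choose $k$ with $\lambda_k(f)<0$. Near $f$, the set $\mathcal N$ is the zero set of $\lambda_1\cdots\lambda_k$. Hence $\mathcal N$ is closed, and by (d) it has empty interior. A Gaussian vector whose Cameron–Martin space contains $f_*$ is the sum of a non-degenerate Gaussian multiple of $f_*$ and an independent vector. The last assertion therefore follows from (d) and Fubini's theorem. $\square$

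## 4. The local stable manifold theorem for the stochastic Navier–Stokes equations

In this section $\kappa>1$. We apply Theorem 2.1 to the local structure of the flow near its stationary solution.

*(a) Stable and unstable manifolds.*

**Theorem 4.1.** *Let $\nu>0$ and $f\notin\mathcal N$, and let $i$ be the number of positive exponents. On a shift-invariant event of probability one, there are $C^\infty$ local submanifolds $\tilde{\mathcal S}(\omega)$ and $\tilde{\mathcal U}(\omega)$ of $H$ through $Y(\omega)$ with the following properties.*

*(i) $\dim\tilde{\mathcal U}=\operatorname{codim}\tilde{\mathcal S}=i$, and $H=T_Y\tilde{\mathcal U}\oplus T_Y\tilde{\mathcal S}$.*

*(ii) For $u_0\in\tilde{\mathcal S}(\omega)$,*
$$\limsup_{t\to\infty}t^{-1}\log|U(t,u_0,\omega)-Y(\theta_t\omega)|\le\lambda_{i+1}<0.$$

*(iii) If $i\ge1$, each point of $\tilde{\mathcal U}(\omega)$ has a backward trajectory $y$ with*
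$$\limsup_{t\to\infty}t^{-1}\log|y(-t)-Y(\theta_{-t}\omega)|\le-\lambda_i<0.$$

*(iv) For all sufficiently large $t$,*
$$U(t,\tilde{\mathcal S}(\omega),\omega)\subset\tilde{\mathcal S}(\theta_t\omega),\qquad\tilde{\mathcal U}(\omega)\subset U(t,\tilde{\mathcal U}(\theta_{-t}\omega),\theta_{-t}\omega).$$

*Proof.* Theorem 2.1 of [M-Z-Z] gives these conclusions at a hyperbolic stationary point of a smooth perfect cocycle, under two conditions. First, for $t>0$ the cocycle must map bounded sets to relatively compact sets. Second, for all $j$ and $T$ and on every ball,
$$\mathbb E\log^+\sup_{0\le r,t\le T}\|U(t,Y(\theta_r\omega)+\cdot\,,\theta_r\omega)\|_{C^j}<\infty.\tag{4.1}$$
Smoothness and compactness are standard for (1.2), so only (4.1) needs checking.

For $w(0)$ in a fixed ball, the energy estimate for (1.2) gives
$$\sup_{[0,T]}|w|^2+\int_0^T|w|_1^2\le C\exp\Big(C\int_0^T|\omega|_\sigma\Big).$$
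Ladyzhenskaya's inequality, applied successively to the variational equations, gives
$$\|D^jU(t)\|\le C_j\exp\Big(C_j\int_0^T|\omega+w|_1^2\Big).$$
So it suffices to know that $\sup_{[0,1]}|\omega|_1^2$ is integrable and that $\int_0^1|\omega|_\sigma$ has all exponential moments. By Lemmas 3.1 and 3.7(i),
$$\mathbb P\Big(\sup_{[0,1]}|\omega|_s>R^{m_1}\ \text{ or }\ \int_0^1|\omega|_\sigma>R^{0.6}\Big)\le Ce^{-cR},$$
which implies both. $\square$

*(b) Dependence on the amplitude of the force.*

**Theorem 4.2.** *For every $f\in H^\alpha$, the number of positive exponents at the force $f+af_*$ is a step function of $a$ with finitely many jumps. It vanishes for large $|a|$, and it changes by at most one across each exceptional amplitude.*

*Proof.* The exponents are continuous and tend to $-\infty$, so their signs are locally constant outside $\mathcal N$. By Theorem 2.1(a), at most one exponent vanishes at any given force. The rest is Theorem 2.1(c) and (d). $\square$

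*(c) Dependence on the viscosity.*

**Theorem 4.3.** *Fix $Q$ and $f\in H^\alpha$. For Lebesgue-almost every $a$, the conclusions of Theorem 4.1 hold for the force $f+af_*$ at almost every viscosity $\nu>0$.*

*Proof.* Lemma 3.11, with a fixed initial state, shows that each exponent is a Borel function of $(\nu,a)$. For each $\nu$, only finitely many $a$ are exceptional. Apply Fubini's theorem. $\square$

*Remarks.*

(i) The stationary point $Y$ is defined on the path space $\Omega$, which is an extension of Wiener space. We do not claim that it is a function of the noise alone.

(ii) The assumption $\kappa>1$ enters only through Lemma 3.13. On the square torus, Theorem 2.1(b) leaves a dichotomy: either hyperbolicity holds for an open dense set of forces, or one exponent vanishes for every force. We conjecture that the first alternative always holds.

(iii) The theorem does not decide whether a prescribed force, such as $f=0$, is exceptional at a prescribed viscosity. Are the exponents also analytic in $\nu$? A change of viscosity is not a Cameron–Martin shift, so the present argument does not answer this.
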